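\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Mh}{\widehat M}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}

\title{Hyperbolic Dehn filling in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of Thurston's hyperbolic Dehn filling theorem in every dimension $n\ge3$, by letting the holonomy deform in a fixed larger group $\SO(d,1)$. Every cusped arithmetic hyperbolic $n$-manifold has a finite cover $M$ with the following property: once finitely many slopes are excluded on each cusp, the fundamental group of every Dehn filling of $M$ is a geometrically finite subgroup of $\SO(d,1)$, and these subgroups converge strongly to the lattice $\pi_1M$. The same lattice is also a strong limit of convex cocompact groups. In odd dimensions, we show that no such theorem can hold for all long group-theoretic fillings.
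\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston's hyperbolic Dehn filling theorem exhibits a cusped hyperbolic $3$-manifold of finite volume as a limit of its own Dehn fillings. After finitely many slopes are excluded on each cusp, every filling is hyperbolic, and the holonomies of the fillings converge to the original one.

A hyperbolic $n$-manifold with toral cusps can be filled for any $n$, by gluing in copies of $D^2\times T^{n-2}$. Long fillings carry metrics of nonpositive curvature \cite{Sch89} and also Einstein metrics \cite{And06,Bam12}. For $n\ge4$ they are never hyperbolic, and the original lattice is locally rigid in $\SO(n,1)$ \cite{GR70}. So an analog of Thurston's theorem has to deform the lattice in a larger Lie group. There are two things to prove:
\begin{enumerate}[label=\arabic*.]
\item For every long slope, some representation close to the holonomy kills that slope and is well behaved on the cusp subgroups.
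\item Such a representation is geometrically finite, and kills nothing more than it has to.
\end{enumerate}
Weisman \cite{Wei25} gave a general form of the second step, valid in any semisimple Lie group, extending work of McMullen \cite{McM99} in real hyperbolic space. He points to the first step as the one which lacks a general approach \cite[Remark 1.1]{Wei25}. In this paper we carry out the first step in every dimension.

\subsection{The Dehn filling theorem}

Let $n\ge3$, and let $\mathfrak q$ be a rational quadratic form of signature $(n,1)$. We write $\Lambda(r)$ for the principal congruence subgroup of level $r$ in $\SO_0(\mathfrak q)\cap\GL(n+1,\Z)$. Every nonuniform arithmetic lattice in $\mathrm{Isom}(\Hy^n)$ is commensurable with such a group (see \cite{LM93}).

Suppose that $M=\Hy^n/\Gamma$ has finite volume and toral cusps, and let $P_c\cong\Z^{n-1}$ be the fundamental group of the cusp $c$. A \emph{filling vector} $m$ assigns to each cusp either a nonzero element $m_c\in P_c$, or the symbol $\infty$, which means that $c$ is left unfilled. Let $\Gamma(m)$ be the quotient of $\Gamma$ by the normal closure of the elements $m_c\neq\infty$, and put $|m|=\min_c|m_c|$. If every $m_c$ is primitive, then $\Gamma(m)$ is the fundamental group of the closed filled manifold $M(m)$.

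\begin{theorem}\label{thm:main}
For each $\mathfrak q$ there is a level $r_0$ such that every finite-index subgroup $\Gamma<\Lambda(r_0)$ has the following property. There are an integer $d$ and a representation $\tau:\Gamma\to\SO(d-n)$, with finite image and trivial on the cusp subgroups, such that whenever each $m_c$ avoids a finite subset of $P_c$, there is a representation $\rho_m:\Gamma\to\SO_0(d,1)$ satisfying:
\begin{enumerate}[label=(\arabic*)]
\item $\rho_m$ induces a discrete and faithful representation of $\Gamma(m)$.
\item $\rho_m(\Gamma)$ is geometrically finite, and its maximal parabolic subgroups are the conjugates of the groups $\rho_m(P_c)$.
\item As $|m|\to\infty$, the representations $\rho_m$ converge strongly to the direct sum $\rho_\infty$ of the inclusion $\Gamma<\SO_0(n,1)$ and $\tau$. Their limit sets converge to the round sphere $\partial\Hy^n$.
\end{enumerate}
\end{theorem}

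The theorem applies to a finite cover of any cusped arithmetic hyperbolic manifold, and then to all further finite covers. The dimension $d$ does not depend on $m$, and the slopes on different cusps are independent of each other. As far as we know, no hyperbolic manifold of dimension at least $4$ was previously known to satisfy such a theorem, with values in any Lie group.

\begin{corollary}\label{cor:bundle}
Let $M=\Hy^n/\Gamma$ be as in Theorem~\ref{thm:main}. After finitely many slopes are excluded on each cusp, the groups $\pi_1M(m)$ are linear in bounded dimension, hence residually finite. Moreover, the total space of some vector bundle of bounded rank over $M(m)$ is homeomorphic to a complete, geometrically finite hyperbolic manifold.
\end{corollary}

\subsection{Fillings of higher rank}

One can also kill subgroups $N_c<P_c$ of larger rank. Our construction realizes some of these fillings, in every rank.

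\begin{theorem}\label{thm:higher}
Let $\Gamma,d,\rho_\infty$ be as in Theorem~\ref{thm:main}, and choose a direct summand $P_c'$ of each $P_c$. Then $\rho_\infty$ is a strong limit of representations $\rho_l:\Gamma\to\SO_0(d,1)$ with geometrically finite image, whose kernels are normally generated by finite-index subgroups of the groups $P_c'$. If $P_c'=P_c$ for all $c$, the images are convex cocompact.
\end{theorem}

It is natural to hope for a version of Theorem~\ref{thm:main} covering all sufficiently long fillings in the sense of \cite{Osi07,GM08}. At least in odd dimensions, there is none.

\begin{theorem}\label{thm:obstruction}
Let $M$ be an orientable cusped hyperbolic manifold of finite volume and odd dimension $n\ge3$, with toral cusps. For every $d$, there are arbitrarily long fillings of $\pi_1M$, with each $P_c/N_c$ of prime order, which do not embed in $\GL(d,\C)$.
\end{theorem}

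\subsection{Related work}

Choi--Lee--Marquis \cite{CLM20} used Coxeter polytopes to find convex projective orbifold fillings of certain hyperbolic orbifolds of dimensions $4$ to $7$. There the filling slopes run through multiples of fixed vectors. They ask for a manifold of dimension at least $4$ whose fillings are convex projective, with finitely many exceptions on each cusp \cite[Question 1.1]{CLM20}. We do not answer that question: Theorem~\ref{thm:main} is its counterpart with $\SO(d,1)$ in place of $\mathrm{PGL}(n+1,\R)$. Martelli--Riolo \cite{MR18} found a different kind of hyperbolic filling in dimension $4$.

Wise's theory gives linear fillings when the kernels lie in suitable finite-index subgroups of the cusp groups \cite[Theorem 15.6]{Wis21}; see also \cite{GM22}. That condition may exclude every primitive slope, and the method gives no bound on the dimension.

Our deformations are related to bending \cite{JM87}. Bending along intersecting hypersurfaces is obstructed in general, although orthogonal hypersurfaces \cite{Bob19} and branched hypersurfaces \cite{Mon26} can sometimes be used. We also borrow three ideas. Walls give homomorphisms to right-angled reflection groups \cite{HW08,BHW11}. Gram or Cartan matrices can be used to build discrete representations of cubulated groups \cite{DH13,DFWZ23}. Finally, as in Nash's work \cite{Nas54}, one writes a metric as a sum of squares of linear forms and winds each form around a circle.

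\subsection{Proof strategy}

The model for a filled cusp is an isometric immersion of a horosphere $\R^{n-1}$ into a larger Euclidean space. It is the product of a multiple of the projection onto $m_c^\perp$ with several maps to large circles. Each circle factor depends on one integral linear form $h$, and closes up when $h$ increases by $|h(m_c)|$.

We realize a polygonal version of this picture by folding $\Hy^n$ along totally geodesic hypersurfaces, using reflections of $\Hy^d$. The hypersurfaces cross at arbitrary angles. We use the extra dimensions to make the corresponding reflections commute anyway.

A hypersurface used at one cusp also enters other cusps, where it must do no harm. For this reason we join hypersurfaces in pairs, half a period apart in each cusp, to form \emph{walls}. Two parallel mirrors in this position contribute nothing to the cusp holonomy, while two mirrors at angle $\pi/k$ contribute a rotation of order $k$. Everything then comes down to completing a partially specified Gram matrix to a positive semidefinite one. Closing a cusp forces this matrix to be singular, so the completion problem has no slack. We solve it after passing to a finite cover in which short cycles of walls lift.

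\subsection{Outline of the paper}

Section~\ref{sec:background} recalls the results on Dehn filling we need and proves a lifting lemma. We construct walls in Section~\ref{sec:walls} and fold along them in Section~\ref{sec:folding}. Section~\ref{sec:closing} solves the completion problem. We prove Theorems~\ref{thm:main} and~\ref{thm:higher} in Section~\ref{sec:proofs}, and Theorem~\ref{thm:obstruction} in Section~\ref{sec:obstruction}.

\section{Geometric and group-theoretic Dehn filling}\label{sec:background}

\subsection{Strong convergence}

Representations $\rho_l$ converge \emph{strongly} to $\rho$ if they converge pointwise, and the closures of their images converge to the closure of the image of $\rho$ in the Chabauty topology. The second step of the introduction is supplied by the following result.

\begin{theorem}[Weisman]\label{thm:weisman}
Let $\rho:\Gamma\to\SO_0(d,1)$ be faithful, non-elementary and geometrically finite, and let $\mc P$ represent the conjugacy classes of maximal parabolic subgroups. Suppose that $\rho_l\to\rho$ pointwise, and that $\rho_l|_P\to\rho|_P$ strongly for each $P\in\mc P$. Then $\rho_l\to\rho$ strongly, and the limit sets converge. For large $l$, the group $\rho_l(\Gamma)$ is geometrically finite, each of its maximal parabolic subgroups is conjugate to some $\rho_l(P)$, and $\ker\rho_l$ is normally generated by the groups $\ker(\rho_l|_P)$.
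\end{theorem}

Except for the last assertion, this is \cite[Theorems 1.4, 1.11 and Proposition 7.3]{Wei25}. For the last assertion, let $\gamma_l$ be an element of the filled group which is killed by $\rho_l$. By \cite[Lemma 5.15]{Wei25}, the word lengths of the $\gamma_l$ are bounded. Since $\rho$ is faithful, $\gamma_l=1$ for large $l$.

\subsection{Lifting polygons from a finite quotient}

``Virtually special'' will mean virtually compact special. Let $G$ be a virtually special hyperbolic group, and let $\mc Q$ be a finite family of quasiconvex subgroups, not all finite. The \emph{height} of $\mc Q$ is the largest number of distinct cosets $gQ$, with $Q\in\mc Q$, for which the groups $gQg^{-1}$ have infinite intersection. It is finite.

The family $\mc Q$ induces a peripheral structure $\mc P$ on $G$, consisting of quasiconvex subgroups. Each $Q\in\mc Q$ is relatively quasiconvex, and meets each peripheral subgroup $gPg^{-1}$ in a subgroup which is finite or of finite index. A filling with kernels $N_P\lhd P$ is a \emph{$\mc Q$-filling} if $gN_Pg^{-1}<Q$ whenever $gPg^{-1}\cap Q$ is infinite. Let $K$ be the normal closure of the $N_P$, and let $X$ be the cusped space of $(G,\mc P)$. We use four facts.
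\begin{enumerate}[label=(\alph*)]
\item\label{f:height} For sufficiently long $\mc Q$-fillings with all $P/N_P$ finite, $G/K$ is hyperbolic, and the image of $\mc Q$ is a quasiconvex family of smaller height. See \cite[Appendix A]{Ago13} and \cite[Section 6]{GM23}. (A family reduces to a single subgroup: in the free product of $G$ with a free group, take the free product of two conjugates of each $Q$, by distinct free generators.)
\item\label{f:msqt} There are finite-index subgroups $\dot P<P$ such that $G/K$ is virtually special whenever each $N_P$ has finite index in $\dot P$ \cite{Wis21,AGM16}.
\item\label{f:deep} There is $R$ such that, if a geodesic of $X$ with endpoints in a coset $xQ$ reaches depth $R$ in a horoball $O$, then $xQx^{-1}\cap\Stab(O)$ is infinite \cite[Proposition A.6]{MM10}.
\item\label{f:short} Given $R'$, all sufficiently long fillings have $K\cap P=N_P$ and satisfy the following. If $1\ne z\in K$, then a geodesic from $1$ to $z$ reaches depth $R'$ in some horoball $O$, and $d_X(1,\kappa z)<d_X(1,z)$ for some $\kappa\in K\cap\Stab(O)$. See \cite[Lemma 4.1]{AGM09}, as restated in \cite[Lemma 4.1]{GM21}.
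\end{enumerate}
The shortening argument in the next proof comes from \cite[Section 6]{GM23}.

\begin{lemma}\label{lem:polygon}
Let $G$ be a virtually special hyperbolic group, $\mc Q$ a finite family of quasiconvex subgroups, and $\Phi\subset G$ a finite set. There is a finite-index subgroup $G_1\lhd G$ with the following property. If $j\le4$, $q_i\in Q_i\in\mc Q$, $f_i\in\Phi$ and $q_1f_1\cdots q_jf_j\in G_1$, then there are $q_i'\in q_i(Q_i\cap G_1)$ such that $q_1'f_1\cdots q_j'f_j=1$.
\end{lemma}

\begin{proof}
We induct on the height. If all groups in $\mc Q$ are finite, there are finitely many products to consider, and we use residual finiteness of $G$.

Otherwise, choose a $\mc Q$-filling satisfying \ref{f:height}, \ref{f:msqt} and \ref{f:short}, with $R'$ large. This is possible because each $P$ is residually finite, and each $Q$ has finitely many conjugacy classes of infinite intersections with peripheral subgroups. Apply the inductive hypothesis to $G/K$, and let $G_1$ be the preimage of the resulting subgroup.

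Given a product in $G_1$, we get $q_i'\in q_i(Q_i\cap G_1)$ with $z=q_1'f_1\cdots q_j'f_j\in K$. Choose them to minimize $d_X(1,z)$. Suppose that $z\ne1$, and take $O$ and $\kappa$ from \ref{f:short}. The product describes a geodesic polygon in $X$ with at most nine sides. This polygon is uniformly thin, and the sides labelled $f_i$ have bounded depth. So if $R'$ is large, some side labelled $q_i'$ reaches depth $R$ in $O$. Its endpoints lie in $xQ_i$, where $x=q_1'f_1\cdots q'_{i-1}f_{i-1}$. By \ref{f:deep} and the definition of a $\mc Q$-filling, $x^{-1}\kappa x\in Q_i\cap K$. Replacing $q_i'$ by $x^{-1}\kappa xq_i'$ replaces $z$ by $\kappa z$, which contradicts minimality.
\end{proof}

\section{Walls in the coned-off manifold}\label{sec:walls}

In this section we choose the level $r_0$, construct walls, and find a finite cover in which the walls meet in a simple pattern. Nothing here depends on the filling slopes.

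\subsection{Choosing hyperplanes}

Call a finite set of lines in a Euclidean vector space \emph{ample} if the orthogonal projections onto them span the space of symmetric endomorphisms, and the identity is a combination of these projections with all coefficients positive. Equivalently, the identity is interior to the convex cone which they generate. Ample sets exist, since the identity is interior to the cone of positive semidefinite matrices. Ampleness is preserved by perturbing the lines and by adding new ones.

Fix a neat principal congruence subgroup $\Lambda$. The stabilizer $\Lambda_\xi$ of a parabolic point $\xi$ is a lattice in the translation space $V_\xi\cong\R^{n-1}$ of a horosphere. A \emph{rational hyperplane} of $\Hy^n$ is one orthogonal to a rational vector. Its $\Lambda$-orbit is locally finite, and its stabilizer acts on it with finite covolume. A hyperplane through $\xi$ has a normal line in $V_\xi$, and every rational line arises from a rational hyperplane.

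Fix a $\Lambda$-invariant family of horoballs $O_\xi$ with disjoint closures. We choose a finite union $\mc H$ of orbits of rational hyperplanes, such that:
\begin{enumerate}[label=(H\arabic*)]
\item\label{h:ample} For each $\xi$ and each nonzero $v\in V_\xi$, the normal lines at $\xi$ which are not orthogonal to $v$ form an ample set.
\item\label{h:cross} Every geodesic segment of length $1$ with midpoint outside $\bigcup O_\xi$ crosses a hyperplane of $\mc H$ transversely.
\end{enumerate}
For \ref{h:ample}, take at each cusp $n-1$ disjoint ample sets of rational lines, with their union in general position. Then $v^\perp$ contains at most $n-2$ of the lines, so it misses one of the sets. Condition \ref{h:cross} follows from compactness and the density of rational hyperplanes.

Only finitely many $\Lambda_\xi$-orbits in $\mc H$ meet $\partial O_\xi$. So there are smaller invariant horoballs $O'_\xi$, at depth more than $1$ in $O_\xi$, such that each hyperplane of $\mc H$ meeting $O'_\xi$ passes through $\xi$. Give $V_\xi$ the metric of $\partial O'_\xi$.

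Fix a smooth function $\varphi:[0,2]\to[0,1]$ with $\varphi''>0$ on $(0,2]$, equal to $\frac14\sinh s$ near $0$ and to $e^{s-2}$ near $2$. Choose an \emph{even} integer $r$ so large that, for all $\xi$, neither $r\Lambda_\xi$ nor its projection to any normal line contains a nonzero vector shorter than $8\pi$.

We choose $r_0$ so that $\Lambda(r_0)<\Lambda$ and $\Lambda(r_0)\cap\Lambda_\xi\subset r\Lambda_\xi$ for all $\xi$. To see that this is possible, note that $p\mapsto2\log p=2(p-1)-(p-1)^2$ embeds $\Lambda_\xi$ in the additive group of integer matrices. Let $e$ be a common multiple of the indices of these images in their saturations. If $p\equiv1$ modulo $re$, then $p\in r\Lambda_\xi$.

Until the end of Section~\ref{sec:proofs}, we fix a finite-index subgroup $\Gamma<\Lambda(r_0)$ and put $M=\Hy^n/\Gamma$. For each cusp $c$ we fix a parabolic point $\xi$ over it and write $V_c=V_\xi$, so that $P_c$ is a lattice in $V_c$.

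\subsection{Walls and pieces}

Replace each cusp $O'_\xi/P_c$ of $M$ by the cone on the flat torus $T=V_c/P_c$, with metric $ds^2+\varphi(s)^2g_T$. This gives the \emph{cone-off} $\Mh$ of \cite{MS97,FM10}. We identify the complement of the cone points with $M$, by reparameterizing the vertical coordinate.

The smooth part of $\Mh$ has curvature bounded above by a negative constant. Near a cone point, $\Mh$ is the hyperbolic cone on a flat torus of systole at least $2\pi$, so it is CAT$(-1)$ there \cite[II.3.14]{BH99}. Thus the universal cover $Y$ of $\Mh$ is CAT$(-\epsilon)$ for some $\epsilon>0$, and $G=\pi_1\Mh$ is hyperbolic. Note that $G$ is the quotient of $\Gamma$ by the normal closure of all the $P_c$.

A \emph{direction} $a$ consists of a cusp $c$ of $M$ together with one of the normal lines $\R u_a\subset V_c$, where $|u_a|=1$. Write
\[
\ip{p}{u_a}=\mu_ah_a(p),\qquad \mu_a>0,\quad h_a:P_c\to\Z\text{ onto}.
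\]
The hyperplanes with direction $a$ cut $T$ in finitely many fibers of the map $T\to\R/\mu_a\Z$. Since $r$ is even, $\frac12P_c\subset\Lambda_\xi$, so this set of fibers is invariant under translation by $\mu_a/2$. Call two fibers \emph{opposite} if they differ by this translation.

The fibers correspond to the ends of the finite-volume hypersurfaces of $M$ defined by $\mc H$. Take the abstract disjoint union of these hypersurfaces, and add one point for each pair of opposite ends, joining them. The result is a compact space which maps to $\Mh$.

This map is locally an isometric embedding. Indeed, the hypersurfaces are still totally geodesic away from the cone points. In the universal cover of the link of a cone point, two opposite fibers lift to parallel hyperplanes at least $\pi$ apart. So their union contains each geodesic of length less than $\pi$ between two of its points, and the cone on it is convex. By \cite[II.4.14]{BH99}, the universal cover of each component embeds in $Y$ as a convex set. We call these sets and their translates \emph{walls}. They form a locally finite family with cocompact stabilizers.

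A wall is a tree of hypersurfaces, joined in pairs at cone points. At each of its cone points it has a direction. A \emph{co-orientation} of a wall is a unit normal field on its smooth part which, at each cone point, gives the \emph{same} vector of $V_c$ on both hypersurfaces. We call this vector the normal at the cone point. Walls are simply connected, so they have co-orientations. The inner product of the normals of two co-oriented walls is locally constant on their intersection. It is therefore constant, because the intersection is convex.

Given a direction $a$, cut a wall at all the cone points where it has direction $a$. The resulting closed subsets are its \emph{$a$-pieces}. Pieces are also convex, and form a locally finite family with cocompact stabilizers.

\begin{lemma}
The group $G$ is virtually special.
\end{lemma}

\begin{proof}
Two opposite fibers cut a torus into two parts, so a wall $\Sigma$ locally separates $Y$ into two sides. Since $Y$ is simply connected, the two sides are defined globally. A bi-infinite geodesic of $Y$ cannot stay in the disjoint bounded sets which come from the $O_\xi$. By \ref{h:cross}, it crosses some wall $\Sigma$ transversely at a smooth point. By convexity its distance from $\Sigma$ then grows linearly in both directions, so its endpoints lie outside $\partial\Sigma$ and on different sides. Thus any two points of $\partial G$ are separated by a quasiconvex codimension-one subgroup. By \cite[Theorem 1.4]{BW12}, $G$ acts properly and cocompactly on a CAT$(0)$ cube complex, and Agol's theorem \cite{Ago13} applies.
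\end{proof}

\subsection{A finite cover}

The images of walls and pieces in a cover of $\Mh$ are again called walls and pieces. A \emph{hinge at $x$} is the pair of $a$-pieces of a wall which meet at a cone point $x$ where the wall has direction $a$.

\begin{proposition}\label{prop:cover}
There is a finite regular cover $\Mh_1\to\Mh$ in which:
\begin{enumerate}[label=(F\arabic*)]
\item\label{c:emb} Distinct lifts to $Y$ of a wall, or of a piece, are disjoint. Every wall has a co-orientation.
\item\label{c:angle} The inner product of the normals of two co-oriented walls is the same at all their common points.
\item\label{c:tri} If $(A^+,A^-)$ is a hinge at $x$, then $A^+\cap A^-=\{x\}$, and every piece meeting both $A^+$ and $A^-$ contains $x$.
\item\label{c:quad} If $(B^+,B^-)$ is also a hinge, $A^+$ meets $B^+$, and $A^-$ meets $B^-$, then $x\in B^+\cup B^-$.
\end{enumerate}
\end{proposition}

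\begin{proof}
Properties \ref{c:angle}--\ref{c:quad} hold in $Y$. For the last two, note that the geodesic from a point of $A^+$ to a point of $A^-$ passes through $x$, and that pieces and the set $B^+\cup B^-$ are convex.

Choose representatives for the $G$-orbits of walls and pieces, and let $\mc Q$ consist of their co-orientation preserving stabilizers. Let $\Omega\subset Y$ be a compact set which contains a fundamental set for each of these groups on its wall or piece. Put $\Phi=\{f:f\Omega\cap\Omega\ne\emptyset\}$. Take $G_1$ from Lemma~\ref{lem:polygon}, and let $\Mh_1=Y/G_1$.

A \emph{$j$-gon} is a cyclic sequence of $j$ walls or pieces, together with a common point of each consecutive pair. We claim that every $j$-gon in $\Mh_1$ with $j\le4$ is the image of a $j$-gon in $Y$. This gives \ref{c:angle}--\ref{c:quad}.

Lifting one step at a time, we get sets $Z_1,\dots,Z_j$ and points $x_{i-1},x_i\in Z_i$, with $x_j=\gamma x_0$ for some $\gamma\in G_1$. Choose $g_i\in G$ so that $g_i^{-1}Z_i$ is a representative, with group $Q_i\in\mc Q$, and $g_i^{-1}x_{i-1}\in\Omega$. Put $g_{j+1}=\gamma g_1$. Choose $q_i\in Q_i$ with $(g_iq_i)^{-1}x_i\in\Omega$. Then $f_i=(g_iq_i)^{-1}g_{i+1}$ lies in $\Phi$, and
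\[
q_1f_1\cdots q_jf_j=g_1^{-1}\gamma g_1\in G_1.
\]
Take $q_i'$ from the lemma, and define $g_1'=g_1$ and $g'_{i+1}=g_i'q_i'f_i$. Then $g_i'g_i^{-1}\in G_1$ and $g'_{j+1}=g_1$. The sets $g_i'g_i^{-1}Z_i$ and the points $g'_{i+1}g_{i+1}^{-1}x_i$ form the required $j$-gon.

Finally, suppose that $\gamma\in G_1$ and that $\gamma Z_1$ meets $Z_1$. The same computation with $j=1$ gives $q_1'f_1=1$. Hence $g_1^{-1}\gamma g_1=q_1f_1\in Q_1$, which proves \ref{c:emb}.
\end{proof}

Let $F$ be the deck group of $\Mh_1$. It acts freely on the cone points, and the map $\Gamma\to F$ kills every $P_c$.

\section{Folding along walls}\label{sec:folding}

In this section we turn certain Gram matrices into representations of $\Gamma$, and compute what these representations do on the cusps.

\subsection{Admissible matrices}

A \emph{fold} is a pair $g=(x,a)$, where $x$ is a cone point of $\Mh_1$ and $a$ is a direction at the cusp below $x$. We say that $g$ is a fold \emph{at $x$}, of \emph{type} $a$. For each fold, choose a co-oriented wall $\Sigma_g\subset\Mh_1$ with direction $a$ at $x$, and label its hinge at $x$ as $(A_g^+,A_g^-)$. We make these choices $F$-equivariantly. Different folds may use the same wall.

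Let $I$ be the finite set of pairs $(g,Z)$, where $g$ is a fold, say of type $a$, and $Z$ is an $a$-piece of $\Sigma_g$. Write $g^\pm=(g,A_g^\pm)$. Two indices are \emph{adjacent} if their pieces meet; in particular each index is adjacent to itself. For adjacent $i=(g,Z)$ and $j=(g',Z')$, let $\iota_{ij}$ be the inner product of the normals of $\Sigma_g$ and $\Sigma_{g'}$. This makes sense by \ref{c:angle}. Let $I_x\subset I$ be the set of indices whose piece contains the cone point $x$.

The construction depends on the following parameters: a set of \emph{active} directions, and for each active direction $a$, an integer $k_a\ge9$ and a weight $t_a>0$. For active $a$, put
\[
\theta_a=\pi/k_a,\qquad\psi_a=\lfloor\sqrt{k_a}\rfloor\,\theta_a,\qquad\ell_a=2\sin(\theta_a/2).
\]
For inactive $a$, put $\theta_a=\psi_a=\ell_a=t_a=0$. A fold is active if its type is.

Define a symmetric $I\times I$ matrix $C$, which is block diagonal with one block for each fold. In the block of a fold $g$ of type $a$, the diagonal entries are $1$, the entries at $(g^+,g^-)$ and $(g^-,g^+)$ are $\cos\theta_a$, and all other entries are $\cos\psi_a$. Put $y_{g^+}=\ell_a\sqrt{t_a}$, and $y_i=0$ for the other indices of the block.

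\begin{definition}
A symmetric $I\times I$ matrix $S$ is \emph{admissible} if it is $F$-invariant and positive semidefinite, and
\[
S_{ij}=C_{ij}-y_iy_j\iota_{ij}\qquad\text{for all adjacent }i,j.
\]
\end{definition}

\subsection{The representation}

Let $S$ be admissible, and put $\nu_i=S^{1/2}e_i\in\R^I$. Let $\rho_0$ be the action of $\Gamma$ on $\R^{n,1}\oplus\R^I$ which is standard on the first factor and permutes coordinates, through $F$, on the second.

Suppose that $H\in\mc H$ lies over $\Sigma_g$. Then it lies over a unique piece $Z$ with $i=(g,Z)\in I$, and $\Sigma_g$ gives it a unit normal $u_{g,H}\in\R^{n,1}$. Put
\[
b_{g,H}=y_iu_{g,H}+\nu_i.
\]
Then $\rho_0(\gamma)b_{g,H}=b_{\gamma g,\gamma H}$. If $H$ and $H'$ are equal, cross, or pass through a common parabolic point, then the corresponding indices $i,j$ are adjacent, and
\begin{equation}\label{eq:gram}
\ip{b_{g,H}}{b_{g',H'}}=y_iy_j\iota_{ij}+S_{ij}=C_{ij}.
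\end{equation}
So for fixed $H$ the vectors $b_{g,H}$ are orthonormal. Let $R_H$ be the product of the reflections in these vectors. By \ref{c:emb}, crossing hyperplanes never lie over the same wall. Thus \eqref{eq:gram} shows that the involutions $R_H$ and $R_{H'}$ commute whenever $H$ and $H'$ cross.

Let $o,o'\in\Hy^n$ lie on no hyperplane of $\mc H$. If a generic path from $o$ to $o'$ crosses $H_1,\dots,H_j$ in this order, put $\Theta(o,o')=R_{H_1}\cdots R_{H_j}$. This does not depend on the path. Indeed, a small loop around a codimension-two intersection crosses each hyperplane of a pairwise crossing family twice. The map $\Theta$ is equivariant, and $\Theta(o,o')\Theta(o',o'')=\Theta(o,o'')$. Therefore
\[
\rho(\gamma)=\Theta(o,\gamma o)\rho_0(\gamma)
\]
defines an isometric action of $\Gamma$ on $\Hy^{n+|I|}$. Moving the basepoint to $o'$ conjugates it by $\Theta(o,o')$.

Let $S_\infty$ be the block diagonal matrix in which every entry of every block is $1$. It is admissible when no direction is active, and we let $\rho_\infty$ be the resulting representation. In this case $b_{g,H}$ depends only on $g$, and these vectors form an $F$-invariant orthonormal set in $\R^I$. So $\rho_\infty$ is the sum of the standard representation and a representation $\tau$ with finite image. A loop in a cusp crosses each wall an even number of times, so $\tau$ is trivial on each $P_c$. If $S\to S_\infty$ and all $y_i\to0$, then $\rho\to\rho_\infty$ pointwise.

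The character $\det\rho$ does not depend on the parameters, and is trivial on each $P_c$. Adding a line on which $\Gamma$ acts by this character, we regard all our representations as taking values in $\SO_0(d,1)$, where
\[
d=n+|I|+1.
\]
We ignore this extra line from now on.

\subsection{Holonomy of the cusps}

Let $\xi$ be our parabolic point over $c$, and let $x$ be the corresponding cone point of $\Mh_1$. For a fold $g$ with $x\in\Sigma_g$, let $u_g\in V_c$ be the normal of $\Sigma_g$ at $x$. Say that $g$, of type $a$, \emph{turns at $x$} if it is active and $\Sigma_g$ has direction $a$ at $x$. Then two indices of $g$ lie in $I_x$, and the entry of $C$ between them is $\cos\phi_g$. By \ref{c:tri}, $\phi_g=\theta_a$ if $g$ is a fold at $x$, and $\phi_g=\psi_a$ otherwise. Define a symmetric endomorphism of $V_c$ by
\begin{equation}\label{eq:T}
T_c=\sum_{g\,:\,x\in A_g^+}\omega_g\,y_{g^+}^2\,u_gu_g^{\mathsf T},\qquad
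\omega_g=\begin{cases}1/\sin^2\phi_g&\text{if $g$ turns at $x$,}\\1&\text{otherwise.}\end{cases}
\end{equation}
By equivariance, every cone point over $c$ gives the same $T_c$.

\begin{lemma}\label{lem:cusp}
Take the basepoint in $O'_\xi$. Then $\rho(P_c)$ preserves the horospheres at $\xi$, and acts on the Euclidean space $V_c\oplus\R^I$ preserving an orthogonal product decomposition $U_0\oplus\bigoplus_{x\in\Sigma_g}U_g$. An element $p\in P_c$ acts as follows.
\begin{enumerate}[label=(\arabic*)]
\item On $U_0$ it is a translation, of squared length $\ip{(1-T_c)p}{p}$.
\item If $g$ does not turn at $x$, then $p$ acts trivially on $U_g$.
\item If $g$ has type $a$ and turns at $x$, then $U_g$ is a plane, and $p$ acts by $E_g^{h_a(p)}$, where $E_g$ is a rotation through $\pm2\phi_g$. This rotation moves the origin by $\mu_ay_{g^+}/\sin\phi_g+O(y_{g^+})$.
\end{enumerate}
\end{lemma}

\begin{proof}
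Put the origin at the basepoint. If $H$ has equation $\ip{v}{u_g}=s$, then the reflection in $b_{g,H}$ acts as the Euclidean reflection in
\[
\{(v,z):y_i(\ip{v}{u_g}-s)+\ip{\nu_i}{z}=0\}.
\]
This mirror has unit normal $\bar b_i=y_iu_g+\nu_i$, and $\ip{\bar b_i}{\bar b_j}=C_{ij}$ for $i,j\in I_x$. Let $U_g$ be spanned by the one or two vectors $\bar b_i$ belonging to $g$. These spaces are mutually orthogonal. Let $U_0$ be the orthogonal complement of their sum.

The map $\rho_0(p)$ is translation by $p$, and the reflections belonging to $g$ act on the factor $U_g$ only. So $\rho(P_c)$ preserves the decomposition. By \ref{c:emb}, the hyperplanes through $\xi$ which lie over $\Sigma_g$ have a common direction $a'$ and are spaced $\mu_{a'}/2$ apart. Elements of $\ker h_{a'}$ act trivially on $U_g$. An element $p$ with $h_{a'}(p)=1$ acts on $U_g$ as translation by the projection of $p$, followed by two reflections.

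Suppose that $g$ does not turn. Then both mirrors have the same normal $\bar b_i$, and $U_g$ is a line. Say $u_g=u_{a'}$; the other sign is symmetric. The translation is by $y_i\mu_{a'}$. The two mirrors are at $y_is$ and $y_i(s+\mu_{a'}/2)$, so the product of the reflections, in this order, is translation by $-y_i\mu_{a'}$. This proves (2).

Suppose that $g$ turns. Then the mirrors meet at angle $\phi_g$ and pass within $O(y_{g^+})$ of the origin. If $x\in A_g^+$, then $v\in V_c$ has inner product $y_{g^+}\ip{v}{u_g}$ with one normal and $0$ with the other. Its projection to $U_g$ therefore has length $y_{g^+}|\ip{v}{u_g}|/\sin\phi_g$. This proves (3), where the displacement is to be read as $0$ when $x\notin A_g^+$.

In all cases, the squared length of the projection of $p$ to $U_g$ is the contribution of $g$ to $\ip{T_cp}{p}$. This proves (1).
\end{proof}

\section{Closing the cusps}\label{sec:closing}

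By Lemma~\ref{lem:cusp}, we can only kill $m_c$ if $T_cm_c=m_c$. In this section we show that there are admissible matrices for which this holds.

\begin{proposition}\label{prop:closing}
Fix a set of active directions which is ample at each cusp. There is $\eta\in(0,1)$ with the following property. Consider any sequence of choices of integers $k_a$ and subspaces $W_c\subset V_c$, such that every $k_a$ tends to infinity. Along a subsequence, there are weights $t_a$ converging to positive limits, and admissible matrices $S\to S_\infty$, such that
\begin{equation}\label{eq:closing}
\ip{(1-T_c)v}{v}=\eta\,\mathrm{dist}(v,W_c)^2\qquad\text{for all $c$ and all }v\in V_c.
\end{equation}
\end{proposition}

The proof occupies the rest of the section. All limits and bounds refer to the given sequence, whose index we suppress. We pass to subsequences freely, and assume that each $W_c$ converges.

\subsection{Rescaling}

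In the rows and columns of inactive folds we take $S$ equal to $C$. So we may discard these folds and assume that all folds are active. Write $\ell_i=\ell_a$ when $i$ belongs to a fold of type $a$, and put
\[
\beta_{ij}=C_{ij}/\ell_i\ell_j,\qquad w_i=y_i/\ell_i.
\]
It suffices to find bounded symmetric matrices $\alpha$ such that
\begin{equation}\label{eq:goal}
\alpha\le\beta,\qquad\alpha_{ij}=w_iw_j\iota_{ij}\quad\text{for adjacent }i,j.
\end{equation}
Indeed, we can then average $\alpha$ over $F$ and take $S_{ij}=\ell_i\ell_j(\beta_{ij}-\alpha_{ij})$.

Put $v_g=e_{g^+}-e_{g^-}$. Since $\ell_a^2=2-2\cos\theta_a$, we have $\beta v_g=v_g/2$. On the orthogonal complement of $v_g$ in its block, $\beta$ is at least $(1-\cos\psi_a)/\ell_a^2$, which tends to infinity. So $\beta$ is positive definite, and
\begin{equation}\label{eq:inverse}
\beta^{-1}\longrightarrow\sum_gv_gv_g^{\mathsf T}.
\end{equation}

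For a cone point $x$ over $c$, let $\beta_x$ be the principal submatrix of $\beta$ on $I_x$. Its blocks have size one or two, and inverting them gives
\begin{equation}\label{eq:localinverse}
\beta_x^{-1}\longrightarrow\sum_{g\text{ at }x}v_gv_g^{\mathsf T}.
\end{equation}
Moreover,
\begin{equation}\label{eq:bounded}
\beta\beta_x^{-1}:\R^{I_x}\to\R^I\quad\text{is bounded.}
\end{equation}
For a block $\{i\}$, this map sends $e_i$ to a column of $C$. For a block $\{i,i'\}$ with $C_{ii'}=\cos\phi$, it sends $e_i\pm e_{i'}$ to the vector with entries $(C_{ji}\pm C_{ji'})/(1\pm\cos\phi)$. Only the minus sign needs attention. If $\{i,i'\}=\{g^+,g^-\}$, the numerator vanishes unless $j\in\{i,i'\}$. Otherwise $\phi=\psi_a$, and all entries in this block of $C$ lie in $[\cos\phi,1]$. Either way the quotient is at most $1$ in absolute value.

Define $L_x:\R^{I_x}\to V_c$ by $L_xe_i=w_iu_g$, where $g$ is the fold of $i$. All pairs in $I_x$ are adjacent, so \eqref{eq:goal} prescribes the entire principal submatrix $\alpha_x$. Comparing with \eqref{eq:T}, we have
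\begin{equation}\label{eq:local}
\alpha_x=L_x^{\mathsf T}L_x,\qquad T_c=L_x\beta_x^{-1}L_x^{\mathsf T}.
\end{equation}

\subsection{Choosing the weights}

By \eqref{eq:T}, the tuple $(T_c)$ depends linearly on the tuple $(t_a)$. By \eqref{eq:localinverse}, this linear map converges to
\[
(t_a)\longmapsto\Big(\sum_{a\text{ at }c}t_au_au_a^{\mathsf T}\Big)_c.
\]
By ampleness, the limit map is onto, and it sends a vector with positive entries to the tuple of identity maps. So there is a compact set of positive vectors whose image eventually contains a fixed neighborhood of that tuple. For small $\eta$ we can therefore solve \eqref{eq:closing}, with weights converging to positive limits.

Put $K_x=\beta_x^{-1}L_x^{\mathsf T}W_c\subset\R^{I_x}$. Since $T_c$ is the identity on $W_c$, \eqref{eq:local} gives
\begin{equation}\label{eq:kernel}
(\beta_x-\alpha_x)K_x=0.
\end{equation}
Let $D_x^\infty$ be the span of the vectors $v_g$ for $g$ at $x$. The map $\beta_x^{-1}L_x^{\mathsf T}$ converges to $v\mapsto\sum_{g\text{ at }x}\sqrt{t_a}\ip{v}{u_g}v_g$, where $a$ is the type of $g$. This limit is injective, so $K_x$ converges to a subspace $K_x^\infty\subset D_x^\infty$ of dimension $\dim W_c$. Let $D_x$ be the sum of $K_x$ and a fixed complement of $K_x^\infty$ in $D_x^\infty$. Then $D_x\subset\R^{I_x}$ and $D_x\to D_x^\infty$. The limits are mutually orthogonal, so the sum $D=\bigoplus_xD_x$ is direct and converges to $D^\infty=\bigoplus_xD_x^\infty$.

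By \eqref{eq:bounded} and the equation $\beta v_g=v_g/2$, the restriction $\beta|_D$ is bounded. It follows that
\begin{equation}\label{eq:cross}
\ip{\beta z}{z'}\to0\qquad\text{for bounded }z\in D_x,\ z'\in D_{x'},\ x\ne x'.
\end{equation}
Indeed, $z'=z''+o(1)$ with $z''\in D_{x'}^\infty$, and $\ip{\beta z}{z''}=\frac12\ip{z}{z''}\to0$.

\subsection{An extension lemma}

This is the main use of \ref{c:tri} and \ref{c:quad}. A \emph{partial matrix} is a symmetric function on adjacent pairs of indices. Let $\mc X$ be the space of symmetric $I\times I$ matrices which kill $D$. Let $\mc Y$ be the space of partial matrices whose $I_x\times I_x$ submatrix kills $D_x$ for every $x$.

\begin{lemma}\label{lem:extension}
The restriction map $\mc X\to\mc Y$ is eventually onto, with a uniformly bounded right inverse.
\end{lemma}

\begin{proof}
Define $\mc X^\infty$ and $\mc Y^\infty$ in the same way, using the spaces $D_x^\infty$. We first show that $\mc X^\infty\to\mc Y^\infty$ is onto. Partition $I$ into the pairs $\{g^+,g^-\}$ and singletons. A symmetric matrix lies in $\mc X^\infty$ exactly when it is constant on each product of two classes. So we must show that any $\zeta\in\mc Y^\infty$ takes the same value on all adjacent pairs in such a product.

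Let $g$ be a fold at $x$. If $j$ is adjacent to both $g^+$ and $g^-$, then $j\in I_x$ by \ref{c:tri}, so $\zeta_{g^+j}=\zeta_{g^-j}$. This handles two pairs in the same row or column. The remaining case is that of pairs $(g^+,j)$ and $(g^-,j')$, where $\{j,j'\}$ is a class. By \ref{c:quad}, one of $j,j'$ lies in $I_x$. This gives a third adjacent pair, sharing a row with one of the two and a column with the other. So the values agree in this case too.

Now choose a subspace of $\mc X^\infty$ which maps isomorphically onto $\mc Y^\infty$. Since $\mc X\to\mc X^\infty$ in the Grassmannian, this subspace is a limit of subspaces $\mc X'\subset\mc X$. The restriction map is eventually injective on $\mc X'$, with a uniform lower bound. Its image lies in $\mc Y$ and has dimension $\dim\mc Y^\infty$. But $\mc Y$ is the kernel of a convergent sequence of linear maps, so eventually $\dim\mc Y\le\dim\mc Y^\infty$. Hence the image is all of $\mc Y$.
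\end{proof}

\subsection{Completing the matrix}

By \ref{c:tri}, if $g$ is not a fold at $x$, then at least one of $g^\pm$ lies outside $I_x$. So $\R^{I_x}$ meets $\bigoplus_{x'\ne x}D_{x'}^\infty$ trivially. Consequently there are bounded linear projections $\pi_x:\R^I\to\R^{I_x}$ which kill $D_{x'}$ for all $x'\ne x$. Define a bounded linear map $\Psi:D\to\R^I$ by
\[
\Psi z=\beta z-\pi_x^{\mathsf T}(\beta_x-\alpha_x)z\qquad(z\in D_x).
\]
For $z\in D_x$, it has the following properties, the last by \eqref{eq:kernel}.
\begin{enumerate}[label=(\roman*)]
\item\label{p:loc} The $I_x$-component of $\Psi z$ is $\alpha_xz$.
\item\label{p:cross} If $z'\in D_{x'}$ and $x'\ne x$, then $\ip{\Psi z}{z'}=\ip{\beta z}{z'}$.
\item\label{p:ker} If $z\in K_x$, then $\Psi z=\beta z$.
\end{enumerate}
By \ref{p:loc} and \ref{p:cross}, the form $\ip{\Psi z}{z'}$ on $D$ is symmetric. So $\Psi$ extends to a bounded symmetric matrix $\alpha'$. By \ref{p:loc}, the partial matrix $w_iw_j\iota_{ij}-\alpha'_{ij}$ lies in $\mc Y$. Extend it by Lemma~\ref{lem:extension}, and add the result to $\alpha'$. We get a bounded symmetric matrix $\alpha$, which has the entries prescribed in \eqref{eq:goal} and agrees with $\Psi$ on $D$.

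It remains to show that $\alpha\le\beta$. Equivalently, the eigenvalues of $\beta^{-1}\alpha$, which are real, must be at most $1$. Assume that $\alpha\to\alpha^\infty$. By \eqref{eq:inverse}, the nonzero eigenvalues of $\lim\beta^{-1}\alpha$, with multiplicity, are those of the matrix $(\ip{\alpha^\infty v_g}{v_{g'}})_{g,g'}$. By \ref{p:cross} and \eqref{eq:cross}, this matrix is block diagonal, with one block for each cone point. The block at $x$ is the Gram matrix of the limiting vectors $\sqrt{t_a}\,u_g$. Its nonzero eigenvalues are those of $\lim T_c$. By \eqref{eq:closing}, these are $1$, with multiplicity $\dim W_c$, and $1-\eta$.

So eventually $\beta^{-1}\alpha$ has exactly $\sum_x\dim K_x$ eigenvalues greater than $1-\eta/2$. By \ref{p:ker}, it is the identity on $\bigoplus_xK_x$, so all of these eigenvalues are equal to $1$. This proves \eqref{eq:goal}, and with it Proposition~\ref{prop:closing}.\qed

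\section{Proofs of the filling theorems}\label{sec:proofs}

Let $\rho_l$ be a sequence of representations given by Proposition~\ref{prop:closing}, so that $\rho_l\to\rho_\infty$ pointwise. We record two consequences of Lemma~\ref{lem:cusp}.

First, a rotation $E_g$ of type $a$ has order dividing $k_a$, with equality when $g$ is a fold at $x$. Therefore
\begin{equation}\label{eq:ker}
\ker(\rho_l|_{P_c})=\{p\in P_c\cap W_c:\ h_a(p)\in k_a\Z\text{ for all active $a$ at $c$}\}.
\end{equation}
Second, let $g$ be an active fold at $x$. Then $E_g$ moves the origin by an amount $\delta$ which tends to $\mu_a\lim\sqrt{t_a}>0$. Its $j$th power moves the origin by
\[
\delta\,\frac{|\sin(j\pi/k_a)|}{\sin(\pi/k_a)}\ge\frac{2\delta}{\pi}\,\mathrm{dist}(j,k_a\Z).
\]
The elements which change the basepoint converge. So if $p_l\in P_c$ and $\rho_l(p_l)$ is bounded, then
\begin{equation}\label{eq:proper}
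\mathrm{dist}(p_l,W_c)\quad\text{and}\quad\mathrm{dist}(h_a(p_l),k_a\Z)\quad\text{are bounded}
\end{equation}
for every active $a$ at $c$.

To get strong convergence on $P_c$, it suffices to deduce from \eqref{eq:proper} that, along a subsequence, $p_l$ is congruent modulo $\ker\rho_l$ to a fixed $p\in P_c$. For then $\rho_l(p_l)=\rho_l(p)\to\rho_\infty(p)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take any sequence of filling vectors $m$, indexed by $l$, with $|m|\to\infty$. After passing to a subsequence, each cusp is either always filled or never filled, and at each filled cusp $m_c/|m_c|$ converges to a unit vector $v$.

At a filled cusp, activate the directions which are not orthogonal to $v$, and put
\[
W_c=\R m_c,\qquad k_a=|h_a(m_c)|.
\]
Then $k_a$ is comparable to $|m_c|$. At an unfilled cusp, activate all directions, and put $W_c=0$ and $k_a=l$. By \ref{h:ample}, Proposition~\ref{prop:closing} applies, and gives representations $\rho_l$ along a subsequence.

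At an unfilled cusp, $\rho_l|_{P_c}$ is injective by \eqref{eq:ker}, and \eqref{eq:proper} says that $p_l$ is bounded. At a filled cusp, \eqref{eq:ker} shows that the kernel is $\Z m_c$, since $h_a(sm_c)\in k_a\Z$ exactly when $s\in\Z$. If \eqref{eq:proper} holds, write $p_l=s_lm_c+O(1)$. Changing $p_l$ by an element of the kernel, we may assume that $|s_l|\le1/2$. Then
\[
\mathrm{dist}(h_a(p_l),k_a\Z)=|s_l|k_a+O(1).
\]
So $s_lm_c$ is bounded, and hence so is $p_l$.

Thus $\rho_l\to\rho_\infty$ strongly on each $P_c$, and Theorem~\ref{thm:weisman} applies. The groups $\rho_l(P_c)$ are infinite and preserve horospheres. So for large $l$, the representation $\rho_l$ satisfies (1) and (2), and $\rho_l\to\rho_\infty$ strongly.

Finally, fix a metric for the topology of strong convergence on $\Gamma$ and on each $P_c$. Let $\Delta(m)\in[0,\infty]$ be the distance from $\rho_\infty$ to the set of representations satisfying (1) and (2) for $m$. We have shown that every sequence with $|m|\to\infty$ has a subsequence along which $\Delta(m)\to0$. Hence $\Delta(m)\to0$ as $|m|\to\infty$. In particular, the set is nonempty when $|m|$ is large. Choose $\rho_m$ in it within $\Delta(m)+1/|m|$ of $\rho_\infty$. Then (3) holds.
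\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Activate all directions, and put $W_c=P_c'\otimes\R$ and $k_a=l!$. By \eqref{eq:ker}, the kernel of $\rho_l|_{P_c}$ has finite index in $P_c'$.

Let $h=(h_a):P_c\to\Z^s$ collect the directions at $c$, and suppose that \eqref{eq:proper} holds. After passing to a subsequence and subtracting a fixed element, we have $p_l\in P_c'$, and $h(p_l)$ is congruent modulo $l!$ to a fixed $e\in\Z^s$. The class of $e$ in the finitely generated group $\Z^s/h(P_c')$ is then divisible by every integer. So $e=h(p)$ for some $p\in P_c'$, and $p_l-p\in\ker\rho_l$. Now apply Theorem~\ref{thm:weisman}. If all the groups $\rho_l(P_c)$ are finite, then $\rho_l(\Gamma)$ has no parabolic subgroups, and so it is convex cocompact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundle}]
Linearity is immediate, and residual finiteness follows from Malcev's theorem. For long slopes, $M(m)$ is nonpositively curved \cite{Sch89,FM10}. So it is homotopy equivalent to $\Hy^d/\rho_m(\Gamma)$, and its fundamental group has trivial Whitehead group \cite{FJ93}.

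The manifold $\Hy^d/\rho_m(\Gamma)$ is the interior of a compact manifold $X$ \cite{Bow95}. So $\Hy^{d+n+3}/\rho_m(\Gamma)$ is the interior of $X'=X\times D^{n+3}$, and $\pi_1\partial X'\to\pi_1X'$ is an isomorphism. By general position, the homotopy equivalence $M(m)\to X'$ is homotopic to a smooth embedding in the interior, of codimension at least $3$. By excision and duality, the complement of an open tubular neighborhood is an $h$-cobordism. It is a product by the $s$-cobordism theorem. Thus the interior of $X'$ is homeomorphic to the normal bundle of $M(m)$.
\end{proof}

\section{An obstruction for general fillings}\label{sec:obstruction}

In this section we prove Theorem~\ref{thm:obstruction}. We use a higher-dimensional form of the isotropy property of boundary eigenvalues, which is familiar for $3$-manifolds \cite{NZ85}. We also use Laurent's theorem \cite{Lau84}: the Zariski closure of a set of torsion points in an algebraic torus is a finite union of torsion cosets of subtori.

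\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Put $k=n-1$, which is even, and $\Gamma=\pi_1M$. Let $\mc R$ be the variety of tuples $(\rho,(g_c))$, where $\rho:\Gamma\to\GL(d,\C)$ is a representation and each $g_c\rho(P_c)g_c^{-1}$ is upper triangular. Every representation occurs in $\mc R$. Taking diagonal entries gives a morphism
\[
\varepsilon:\mc R\to\T=\prod_c\T_c,\qquad\T_c=\Hom(P_c,\C^*)^d.
\]
Identify each $P_c$ with $\Z^k$, respecting the boundary orientation. On the Lie algebra of $\T$, consider the $k$-form
\[
\omega(u^1,\dots,u^k)=\sum_c\sum_{j=1}^d\det(u^1_{c,j},\dots,u^k_{c,j}).
\]

We claim that $\varepsilon^*\omega=0$. Tangent vectors to $\mc R$ give classes $z^i\in H^1(M;\mathfrak{gl}_d)$, and the class $\operatorname{tr}(z^1\cup\dots\cup z^k)\in H^k(M;\C)$ vanishes on $[\partial M]$. On $P_c$, after conjugating by $g_c$, the class $z^i$ is represented by an upper triangular cocycle with diagonal $u^i_c$. So this value on $[\partial M]$ is $\omega(u^1,\dots,u^k)$, which proves the claim.

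Apply Laurent's theorem to the torsion points of $\varepsilon(\mc R)$. We get finitely many torsion cosets $\zeta\mathbb S$, in each of which $\varepsilon(\mc R)$ is dense. By generic smoothness, $\omega$ vanishes on the Lie algebra of each $\mathbb S$. Let $\mathbb S_c$ be the identity component of $\mathbb S\cap\T_c$. Evaluate the characters defining $\mathbb S_c$ on vectors $\chi\otimes v\in\C^k\otimes\C^d$. This gives equations $A(\chi)v=0$, where the entries of the matrix $A(\chi)$ are integral linear forms in $\chi$.

Some $d\times d$ minor of $A(\chi)$ is a nonzero polynomial. Otherwise there is a nonzero polynomial vector $v(\chi)$, with rational coefficients, such that $\chi\otimes v(\chi)$ is always tangent to $\mathbb S_c$. Then
\[
\det(\chi^1,\dots,\chi^k)\sum_jv_j(\chi^1)\cdots v_j(\chi^k)=0
\]
identically. Cancel the determinant and set all $\chi^i$ equal. We get $\sum_jv_j(\chi)^k=0$, which is impossible since $k$ is even.

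Now choose distinct large primes $p_c$, and homomorphisms $\chi_c:P_c\to\Z/p_c$ at which these finitely many minors are nonzero modulo $p_c$. We can also make $\chi_c$ nonzero on any given finite set of nonzero elements. So the kernels $N_c=\ker\chi_c$ define an arbitrarily long filling.

A representation $\rho$ of the filled group gives a point $z=(z_c)\in\varepsilon(\mc R)$, with $z_c=\exp(2\pi i\,\chi_c\otimes v_c/p_c)$ for some $v_c\in(\Z/p_c)^d$. It lies in one of the cosets $\zeta\mathbb S$. We may assume that no $p_c$ divides the order of $\zeta$ or the number of components of any $\mathbb S\cap\T_c$. Taking suitable powers of $z$ then shows that $z_c\in\mathbb S_c$. So $A(\chi_c)v_c=0$ modulo $p_c$, and therefore $v_c=0$. Thus $\rho(P_c)$ is finite and unipotent, hence trivial. But $P_c/N_c$ embeds in a sufficiently long filling \cite{Osi07,GM08}, so $\rho$ is not faithful.
\end{proof}

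\end{document}
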